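\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\charac}{char}
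\DeclareMathOperator{\id}{id}

\title{Generic automorphisms of PAC fields and of symplectic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the theory of a PAC field, in a language making it
model-complete, admits a generic automorphism if and only if the field
is separably closed. Nothing is assumed about the characteristic, the
degree of imperfection, the roots of unity or the absolute Galois
group. The proof rests on an equivariant lifting lemma for projective
profinite groups. The same lemma shows that no complete theory of
pseudofinite fields has the amalgamation property for automorphisms,
which answers a question of Chatzidakis and Pillay. Finally, we disprove
the conjecture that an unstable theory never admits a generic
automorphism: infinite symplectic spaces over a finite field admit one.
\end{abstract}

\maketitle
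\tableofcontents

\section{Introduction}\label{sec:intro}

For a model-complete theory $T$, let $T_\sigma$ be the theory of models
of $T$ with a distinguished automorphism $\sigma$. One says that $T$
\emph{admits a generic automorphism} if $T_\sigma$ has a model
companion. Algebraically closed fields \cite{CH} and separably closed
fields \cite{ChSCF} do. Kikyo \cite{Kikyo} proved that an unstable theory
does not, provided that it lacks the independence property or that
$T_\sigma$ has the amalgamation property. Kikyo and Shelah \cite{KS}
obtained the same conclusion from the strict order property. It has been
conjectured that instability alone suffices; see \cite[Section~1]{BK1},
where the conjecture is traced to a survey of Kikyo.

A field is \emph{PAC} if all absolutely irreducible varieties over it
have rational points. PAC fields are a natural test for the conjecture,
since by Duret \cite{Duret} they have the independence property unless
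they are separably closed. For pseudofinite fields, the nonexistence of
a generic automorphism is an unpublished observation of Hrushovski; see
\cite[Introduction]{KS} and \cite[Section~3.11]{CP}. The strongest written
results known to us are two recent theorems of Beyarslan and Kowalski,
both in characteristic zero. The first \cite[Theorem~1.1]{BK1} gives
nonexistence for bounded PAC fields which contain all roots of unity and
have a cyclic extension of prime degree. (A field is \emph{bounded} if it
has finitely many separable extensions of each degree.) The second
\cite[Theorem~1.1]{BK2} gives it for the unbounded Frobenius fields
attached to proper Melnikov formations, by verifying Kikyo's amalgamation
hypothesis. A separate treatment of pseudofinite fields, in the thesis of
F.~N.~Okudan, is announced in \cite{BK1}.

Our first result settles the problem for all PAC fields. By a
\emph{model-complete theory of a field $F$} we mean a model-complete
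definitional expansion of $\Th(F,\boldsymbol d)$, where $\boldsymbol d$
is any tuple from $F$, possibly empty or infinite. The Morleyization of
$\Th(F)$ is an example, and so are the theories in the two results just
quoted.

\begin{theorem}[PAC fields]\label{thm:pac}
Let $F$ be a PAC field and let $T$ be a model-complete theory of $F$.
Then $T_\sigma$ has a model companion if and only if $F$ is separably
closed.
\end{theorem}

The new implication is the one from left to right. It covers positive
characteristic, imperfect fields, and arbitrary absolute Galois groups,
including unbounded ones and those without nontrivial abelian quotients.

Chatzidakis and Pillay asked whether $T_\sigma$ has the amalgamation
property when $T$ is a theory of pseudofinite fields
\cite[end of Section~3]{CP}; the question is repeated in \cite{KS} and
\cite{BK1}. The answer is negative. In particular, Kikyo's criterion
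cannot be used to prove Theorem~\ref{thm:pac}.

\begin{theorem}[No amalgamation]\label{thm:papa}
Let $F$ be a bounded perfect PAC field having a finite extension of degree
divisible by a prime $\ell\ne\charac(F)$, and let $T$ be a model-complete
theory of $F$. Then $T_\sigma$ does not have the amalgamation property.
This applies to every pseudofinite field, and to every bounded PAC field
of characteristic zero which is not algebraically closed.
\end{theorem}

Theorem~\ref{thm:pac} confirms the conjecture for PAC fields. Our last
result shows that in general it is false. For a finite field $k$, let
$\Sp_k$ be the theory of infinite $k$-vector spaces with a nondegenerate
alternating bilinear form. This theory is complete, eliminates
quantifiers and has the independence property. It is also
$\aleph_0$-categorical and supersimple.

\begin{theorem}[An unstable theory with a generic automorphism]
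\label{thm:sp}
For every finite field $k$, the theory $(\Sp_k)_\sigma$ has a model
companion.
\end{theorem}

The proof of Theorem~\ref{thm:pac} keeps the outline of \cite{BK1}, which
goes back to Hrushovski and Chatzidakis: an existential formula fails
along a sequence of parameters, but can be realized at their ultralimit.
We also take two tools from there. These are the coefficientwise action
on power series (see also \cite{BH}) and the observation that inertia
groups along an infinite orbit tend to the identity. In \cite{BK1} this
observation is used to form an infinite product of inertia elements,
which corrects the Galois action on one Kummer extension. We use it
instead to construct a whole section of the absolute Galois group, by
successive lifts through fibre products. For this, the only property of
the Galois group that matters is projectivity.

Section~\ref{sec:tools} contains the tools, including the lifting lemma,
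and Section~\ref{sec:sections} applies them to rational function fields.
Theorems~\ref{thm:pac}, \ref{thm:papa} and~\ref{thm:sp} are proved in
Sections~\ref{sec:pac}, \ref{sec:papa} and~\ref{sec:sp}. The last section
can be read directly after Section~\ref{sub:conv}.

\section{Conventions and algebraic tools}\label{sec:tools}

After fixing conventions, we show how to extend automorphisms to
elementary extensions of a PAC field. We then prove the group-theoretic
lemma behind Theorems~\ref{thm:pac} and~\ref{thm:papa}.

\subsection{Conventions}\label{sub:conv}
Let $T$ be model-complete. An \emph{extension} of a model of $T_\sigma$
always means an extension which is again a model of $T_\sigma$; it is
elementary on the reducts to the language of $T$. The theory $T_\sigma$
is inductive. Hence it has a model companion exactly when its
existentially closed models form an elementary class, and they are then
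the models of the companion. Passing to another model-complete
definitional expansion changes neither the embeddings nor the
existentially closed models.

Homomorphisms of profinite groups are continuous. We write $\Gal(K)$ for
the absolute Galois group of $K$ and identify it with $\Aut(K^{\alg}/K)$.
The letter $p$ denotes the characteristic when it is positive. In
characteristic zero, conditions on $p$-th powers and adjunctions of
$p$-th roots are to be omitted.

\subsection{PAC fields and Hahn series}
We use the following results from \cite[Proposition~11.1.1,
Corollary~11.2.5, Theorem~11.6.2, Lemma~22.3.2 and Theorem~20.3.3]{FJ}.

\begin{fact}\label{fact:pac}
Let $K$ be a PAC field.
\begin{enumerate}
\item The $K$-points of an absolutely irreducible variety over $K$ are
Zariski dense, and algebraic extensions of $K$ are PAC.
\item The group $\Gal(K)$ is projective: a homomorphism from $\Gal(K)$ to
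a quotient of a profinite group lifts to that group.
\item Let $K'$ be a PAC field with the same degree of imperfection as
$K$. Suppose that $K$ and $K'$ are regular over a common subfield $L$ and
that both restriction maps $\Gal(K)\to\Gal(L)$ and $\Gal(K')\to\Gal(L)$
are isomorphisms. Then $K\equiv_LK'$.
\end{enumerate}
\end{fact}

Call an extension $L/K$ \emph{admissible} if it is regular, $L=KL^p$, and
$\Gal(L)\to\Gal(K)$ is an isomorphism. A $p$-basis of $K$ is then a
$p$-basis of $L$. By (iii), an admissible extension of PAC fields is
elementary. The next lemma is a routine consequence of these facts.

\begin{lemma}\label{lem:completion}
Let $K$ be PAC, $L/K$ admissible and $\sigma\in\Aut(L)$. Then $\sigma$
extends to an automorphism of a field $K^*\supseteq L$ such that
$K\preccurlyeq K^*$ and $L$ is relatively algebraically closed in $K^*$.
\end{lemma}

\begin{proof}
Let $V$ be an absolutely irreducible variety over a field $D$, and let
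$t$ be a separating transcendence basis of $D(V)/D$. The field
$D':=D(V)(t^{1/p^\infty})$ is separable algebraic over
$D(t^{1/p^\infty})$ and purely inseparable over $D(V)$. So $D'/D$ is
regular, $D'=D(D')^p$, and $V(D')\ne\emptyset$. Iterating this step
transfinitely, we obtain a PAC field $L_1$, regular over $L$, with
$L_1=LL_1^p$.

As $\Gal(L)\cong\Gal(K)$ is projective, the epimorphism
$\Gal(L_1)\to\Gal(L)$ has a section. Let $L_2$ be the fixed field of its
image in $L_1^{\sep}$. Then $L_2$ is PAC and admissible over $L$, hence
over $K$. Thus $K\preccurlyeq L_2$. Fact~\ref{fact:pac}(iii), applied to
the two embeddings $\id,\sigma\colon L\to L_2$, shows that $\sigma$ is a
partial elementary map of $L_2$. Take for $K^*$ a sufficiently
homogeneous elementary extension of $L_2$.
\end{proof}

For an ordered abelian group $\Gamma$, let $k((\Gamma))$ be the field of
Hahn series $\sum a_\gamma t^\gamma$ over $k$.

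\begin{lemma}\label{lem:hahn}
Let $k$ be perfect and $\Gamma$ divisible, and let $\Gal(k)$ act
coefficientwise on $k^{\alg}((\Gamma))$. Every element algebraic over
$k((\Gamma))$ has an open stabilizer, and $k((\Gamma))/k$ is admissible.
\end{lemma}

\begin{proof}
The stabilizer of a series is the intersection of the stabilizers of its
coefficients, so it is closed. For a series algebraic over $k((\Gamma))$
it has finite index and is therefore open. The coefficients of such a
series lie in a finite extension of $k$. Since $k^{\alg}((\Gamma))$ is
algebraically closed \cite[Corollary~4]{Poonen}, we get
$k((\Gamma))^{\alg}=k^{\alg}\,k((\Gamma))$. It remains to note that
$k((\Gamma))$ is perfect and that $k$ is relatively algebraically closed
in it.
\end{proof}

\subsection{An equivariant lifting lemma}
Let $G$ and $\Pi$ be profinite groups, each with an automorphism denoted
by $\sigma$. Let $(H_i)_{i\in\Z}$ be closed normal subgroups of $\Pi$ such
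that
\begin{equation}\label{eq:H}
\sigma(H_i)=H_{i+1},\quad
\text{and each open subgroup of $\Pi$ contains all but finitely many $H_i$.}
\end{equation}
For $S\subseteq\Z$, let $H^S$ be the closed subgroup generated by the
$H_i$ with $i\notin S$, and put $\Pi_S:=\Pi/H^S$. There are projections
$\Pi_{S'}\to\Pi_S$ for $S\subseteq S'$, and $\sigma$ induces isomorphisms
$\Pi_S\to\Pi_{S+1}$. For a homomorphism $u\colon G\to\Pi_S$ we write
\[
u^\sigma:=\sigma\circ u\circ\sigma^{-1}\colon G\longrightarrow\Pi_{S+1}.
\]
A homomorphism $u$ to $\Pi_\emptyset$ or to $\Pi=\Pi_\Z$ is
\emph{equivariant} if $u^\sigma=u$.

\begin{lemma}\label{lem:lift}
Suppose that $G$ is projective. Every homomorphism
$u_0\colon G\to\Pi_{\{0\}}$ whose projection to $\Pi_\emptyset$ is
equivariant lifts to an equivariant homomorphism $G\to\Pi$.
\end{lemma}

\begin{proof}
Let $u_{-1}$ be the projection of $u_0$ to $\Pi_\emptyset$. We construct
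homomorphisms $u_n\colon G\to\Pi_{[0,n]}$ for $n\ge0$ such that
\begin{equation}\label{eq:un}
u_n\text{ projects to $u_{n-1}$ in $\Pi_{[0,n-1]}$ and to
$u_{n-1}^\sigma$ in $\Pi_{[1,n]}$.}
\end{equation}
For $n=0$ both intervals are empty, and \eqref{eq:un} is the hypothesis.

Let $n\ge1$. By \eqref{eq:un} for $n-1$, both $u_{n-1}$ and
$u_{n-1}^\sigma$ project to $u_{n-2}^\sigma$ in $\Pi_{[1,n-1]}$. Together
they define a homomorphism
\[
G\longrightarrow\Pi_{[0,n-1]}\times_{\Pi_{[1,n-1]}}\Pi_{[1,n]}.
\]
Since $H^{[0,n-1]}H^{[1,n]}=H^{[1,n-1]}$, this fibre product is
$\Pi/(H^{[0,n-1]}\cap H^{[1,n]})$, a quotient of $\Pi_{[0,n]}$.
Projectivity provides the lift $u_n$.

For $i\le j$, put $u_{[i,j]}:=(u_{j-i})^{\sigma^i}$. By \eqref{eq:un},
these maps are compatible with the projections along inclusions of
intervals. By \eqref{eq:H}, we have $\bigcap_nH^{[-n,n]}=1$, so $\Pi$ is
the inverse limit of the groups $\Pi_{[i,j]}$. The limit of the maps
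$u_{[i,j]}$ lifts $u_0$, and it is equivariant because
$u_{[i,j]}^\sigma=u_{[i+1,j+1]}$.
\end{proof}

\section{Equivariant sections over rational function fields}
\label{sec:sections}

In this section we produce extensions of a PAC field with an automorphism
from equivariant sections of Galois groups. We then show that such a
section can be changed at will along an infinite orbit of divisors.

Let $K$ be a PAC field and let $x=(x_1,\ldots,x_d)$ be algebraically
independent over $K$. Theorem~\ref{thm:pac} needs only the case $d=1$.
Put $\Omega:=K(x)^{\alg}$ and consider the exact sequence
\[
1\longrightarrow N\longrightarrow\Pi\longrightarrow G\longrightarrow1,
\qquad
N:=\Gal(K^{\alg}(x)),\quad\Pi:=\Gal(K(x)),\quad G:=\Gal(K).
\]
A \emph{section} is a homomorphism $G\to\Pi$ splitting this sequence. An
automorphism $\sigma$ of $\Omega$ is \emph{affine} if it preserves $K$ and
the $K$-span of $1,x_1,\ldots,x_d$. It then acts on $\Pi$ and $G$ by
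conjugation, so we may speak of equivariant sections.

\begin{lemma}\label{lem:realize}
Let $\sigma$ be affine and let $s$ be an equivariant section. Assume that
$K$ is perfect or that $\sigma(x)=x$. Then there are
$K^*\succcurlyeq K$ containing $K(x)$ and an automorphism of $K^*$
extending $\sigma|_{K(x)}$ with the following property: a separable
polynomial over $K(x)$ has a root in $K^*$ if and only if $s(G)$ fixes
one of its roots in $\Omega$.
\end{lemma}

\begin{proof}
Put $P:=K(x^{1/p^\infty})$. Then $P/K$ is separable, $P=KP^p$, and
$\Gal(P)=\Pi$. Either assumption gives $\sigma(P)=P$. Let $L$ be the fixed
field of $s(G)$ in $P^{\sep}$. Then $L/K$ is separable and $L=KL^p$. Since
$s$ is a section, $\Gal(L)=s(G)$ maps isomorphically onto $G$ and
$L\cap K^{\sep}=K$. Thus $L/K$ is admissible. By equivariance, $\sigma$
normalizes $s(G)$, so $\sigma(L)=L$. Now apply
Lemma~\ref{lem:completion}.
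\end{proof}

By a \emph{divisor} we mean a prime divisor of $\mathbb P^d$ over
$K^{\alg}$, viewed as a valuation ring of $K^{\alg}(x)$. For $d=1$, this
is a point of the projective line. For a set $\Sigma$ of divisors, let
$N_\Sigma\le N$ be the closed subgroup generated by the inertia groups of
all prolongations to $\Omega$ of members of $\Sigma$. A finite Galois
extension $E$ of $K(x)$ or of $K^{\alg}(x)$ is \emph{unramified along
$\Sigma$} if $N_\Sigma$ acts trivially on $E$. An affine automorphism
$\tau$, for instance an element of $\Pi$, permutes the divisors, and
$\tau N_\Sigma\tau^{-1}=N_{\tau\Sigma}$. We need two standard facts.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item The splitting field of a monic polynomial is unramified at every
divisor at which the coefficients are regular and the discriminant is a
unit. In particular, a finite Galois extension is ramified at only
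finitely many divisors.
\item If $\Sigma$ is the set of all divisors, then $N_\Sigma=N$. For
$d=1$ this follows from the Riemann--Hurwitz formula. In general it
follows from purity of the branch locus and the simple connectedness of
$\mathbb P^d$ \cite[X.3.1 and XI.1.1]{SGA1}.
\end{enumerate}

\begin{proposition}\label{prop:modify}
Let $\sigma$ be affine, let $s'$ be an equivariant section, and let $s''$
be any section. Let $\Sigma$ be a $\Pi$-invariant set of divisors such
that the sets $\sigma^i\Sigma$, $i\in\Z$, are pairwise disjoint. Then
there is an equivariant section $s$ such that, for all $g\in G$ and all
finite Galois extensions $E/K(x)$:
\begin{enumerate}
\item $s(g)|_E=s'(g)|_E$ if $E$ is unramified along
$\bigcup_i\sigma^i\Sigma$;
\item $s(g)|_E=s''(g)|_E$ if $E$ is unramified outside $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $H_i:=N_{\sigma^i\Sigma}$ and $U:=N_{\Sigma^c}$, where $\Sigma^c$ is
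the set of divisors not in $\Sigma$. These groups are normal in $\Pi$,
because the sets involved are $\Pi$-invariant. Disjointness and (R1) give
\eqref{eq:H}. Disjointness also gives
$H^{\{0\}}\subseteq H^\emptyset\cap U$.

By (R2), we have $H^\emptyset U=N$. Consequently
\[
\Pi/(H^\emptyset\cap U)=\Pi/H^\emptyset\times_G\Pi/U,
\]
and the pair $(s',s'')$ defines a homomorphism from $G$ to this group.
Using projectivity, lift it to $u_0\colon G\to\Pi_{\{0\}}$. The projection
of $u_0$ to $\Pi_\emptyset$ is that of $s'$, so it is equivariant. Let $s$
be the equivariant lift of $u_0$ given by Lemma~\ref{lem:lift}. It agrees
with $s'$ modulo $H^\emptyset$ and with $s''$ modulo $U$. Hence it is a
section and satisfies (i) and (ii).
\end{proof}

We shall apply this to one family of covers. Let $f\in K[Y]$ be monic,
separable and irreducible, of degree at least $2$. Let $\Delta(u)\in K[u]$
be the discriminant of $f(Y)-u$ with respect to $Y$. Then
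$\Delta(0)\ne0$, and
\[
B:=\{0\}\cup\{u^{-1}\mid u\in K^{\alg},\ \Delta(u)=0\}
\]
is a finite set, algebraic over the coefficients of $f$. For $a\in K$,
put
\[
f_a(Y):=f(Y)-\frac1{x_1-a}.
\]
This is a separable polynomial over $K(x)$. Let $E_a$ be its splitting
field, and let $\Sigma_a$ be the set of hyperplanes $x_1=a+\beta$ with
$\beta\in B$.

\begin{lemma}\label{lem:covers}
The following hold.
\begin{enumerate}
\item The set $\Sigma_a$ is $\Pi$-invariant, and $E_a$ is unramified
outside $\Sigma_a$.
\item For each $a\in K$, there is a section $s_a$ whose image fixes a
root of $f_a$.
\item There is a section $s_\infty$ whose image fixes no root of any
$f_a$, $a\in K$. Every automorphism of $K$ extends to an automorphism of
$\Omega$ which fixes $x$ and for which $s_\infty$ is equivariant.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $B$ is $G$-invariant. At a divisor outside $\Sigma_a$,
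the function $u=1/(x_1-a)$ is regular and $\Delta(u)$ is a unit. This
includes the hyperplane at infinity, where $u$ vanishes. So (R1) applies.

For (ii), let $y$ be a root of $f_a$. The field
$K(x,y)=K(y,x_2,\ldots,x_d)$ is purely transcendental over $K$. So the
subgroup $\Gal(K(x,y))$ of $\Pi$ maps onto $G$, and by projectivity it
contains the image of a section.

For (iii), order $\Gamma:=\Q^d$ lexicographically, with standard basis
$\gamma_1,\ldots,\gamma_d>0$. Embed $\Omega$ in $K^{\alg}((\Gamma))$ over
$K^{\alg}$ so that $x_j=t^{-\gamma_j}$. The coefficientwise action of an
automorphism of $K^{\alg}$ fixes $x$ and therefore preserves $\Omega$.
For elements of $G$, this action defines $s_\infty$. It is continuous by
Lemma~\ref{lem:hahn}, applied to the perfect closure $k$ of $K$. Given an
automorphism of $K$, extend it to $K^{\alg}$ and let it act
coefficientwise as well. Then $s_\infty$ is equivariant.

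A root of $f_a$ fixed by $s_\infty(G)$ would lie in $k((\Gamma))$. As $f$
is monic and $1/(x_1-a)$ has positive valuation, this root would be
integral, and its residue would be a root of $f$ in $k$. But $f$ is
separable and irreducible of degree at least $2$, so it has no root
in~$k$.
\end{proof}

\section{Automorphisms of arbitrary PAC fields}\label{sec:pac}

We now prove Theorem~\ref{thm:pac}. As in \cite[Section~3]{BK1}, there
are three ingredients: (A) realization of an existential formula, (B) an
obstruction to it, and (C) a supply of obstructed parameters. The need to
stay within the given complete theory, called (D) there, is met by
Lemma~\ref{lem:realize}. Our obstruction is not periodicity. It is the
fact that a fixed point cannot separate two elements of the same orbit.

Let $F$ be a PAC field which is not separably closed, and let $T$ be a
model-complete theory of $F$. Fix a monic separable irreducible
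$f\in F[Y]$ of degree at least $2$, and define
\begin{align*}
\varphi(x,z)&:=\exists y\ (x-z)f(y)=1,\\
\Phi(z,w)&:=\exists x\,
\bigl[\sigma(x)=x\ \wedge\ \varphi(x,z)\ \wedge\ \neg\varphi(x,w)\bigr].
\end{align*}
Since $T$ is model-complete, $\Phi$ is equivalent to an existential
formula with parameters from $F$. We say that $(K,\sigma)\models T_\sigma$
is a model \emph{over $F$} if $F\preccurlyeq K$ and $\sigma|_F=\id$. In
that case $f$ is irreducible over $K$, and $K\cap F^{\alg}=F$.

\begin{lemma}[A: realization]\label{lem:A}
Let $(K,\sigma)$ be a model over $F$ and let $a,b\in K$. Suppose that
$\sigma^i(a)-a\notin F$ for all $i\ne0$, and that $\sigma^i(a)-b\notin F$
for all $i\in\Z$. Then $\Phi(a,b)$ holds in an extension of $(K,\sigma)$.
\end{lemma}

\begin{proof}
We use Section~\ref{sec:sections} with $d=1$. By
Lemma~\ref{lem:covers}(iii), extend $\sigma$ to $\Omega$ so that
$\sigma(x)=x$ and $s_\infty$ is equivariant. Since $\sigma$ fixes $f$, it
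preserves $B$, and so $\sigma^i\Sigma_a=\Sigma_{\sigma^i(a)}$. As
$B\subseteq F^{\alg}$, the hypotheses say that these sets are disjoint
from one another and from $\Sigma_b$.

Apply Proposition~\ref{prop:modify} with $\Sigma=\Sigma_a$, $s'=s_\infty$
and $s''=s_a$. By Lemma~\ref{lem:covers}(i), the resulting equivariant
section $s$ agrees with $s_a$ on $E_a$ and with $s_\infty$ on $E_b$. Thus
$s(G)$ fixes a root of $f_a$ and no root of $f_b$. In the extension given
by Lemma~\ref{lem:realize}, the element $x$ witnesses $\Phi(a,b)$.
\end{proof}

\begin{lemma}[B: obstruction]\label{lem:B}
Every model $(K,\sigma)$ over $F$ satisfies $\neg\Phi(a,\sigma^n(a))$ for
all $a\in K$ and $n\in\Z$.
\end{lemma}

\begin{proof}
If $\sigma(x)=x$ and $\varphi(x,a)$ holds, then applying $\sigma^n$ gives
$\varphi(x,\sigma^n(a))$.
\end{proof}

\begin{lemma}[C: a suitable orbit]\label{lem:C}
There are a model $(K,\sigma)$ over $F$ and $a\in K$ such that
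$\sigma^i(a)-\sigma^j(a)\notin F$ whenever $i\ne j$.
\end{lemma}

\begin{proof}
Take a nonconstant $F$-indiscernible sequence $(a_i)_{i\in\Z}$ in a
sufficiently homogeneous $K\succcurlyeq F$. Choose $\sigma\in\Aut(K/F)$
with $\sigma(a_i)=a_{i+1}$, and put $a:=a_0$. If $a_j-a_i\in F$ for some
$i<j$, then indiscernibility gives $a_1-a_0=a_2-a_0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pac}]
Let $F$ be as above, and suppose that $T_\sigma$ has a model companion.
Embed the model from Lemma~\ref{lem:C} in a model $(K,\sigma)$ of the
companion. For a nonprincipal ultrafilter $\mathcal U$ on $\N$, put
\[
(K',\sigma):=(K,\sigma)^{\N}/\mathcal U,
\qquad b:=[(\sigma^n(a))_n]_{\mathcal U}.
\]
This is an existentially closed model of $T_\sigma$, and it is a model
over the diagonal copy of $F$. By Lemma~\ref{lem:B} and \L o\'s's theorem,
it satisfies $\neg\Phi(a,b)$.

For $i\in\Z$ and $c\in F$, we have $\sigma^i(a)-\sigma^n(a)\ne c$ for all
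$n\ne i$. Hence $\sigma^i(a)-b\notin F$. By Lemma~\ref{lem:A}, the formula
$\Phi(a,b)$ holds in an extension of $(K',\sigma)$. This contradicts
existential closedness.

Conversely, if $F$ is separably closed, then the Morleyization of
$\Th(F)$ admits a generic automorphism by \cite{CH} and \cite{ChSCF}. To
allow named parameters, add to the companion their complete type and the
sentences saying that $\sigma$ fixes them.
\end{proof}

\begin{remark}
In \cite{BK1}, boundedness serves to lift $\sigma$ so that it centralizes
$\Gal(K)$. Lemma~\ref{lem:lift} allows $\sigma$ to act on $\Gal(K)$ in any
way. Roots of unity are not needed, because the Galois group of $E_a$
never has to be identified. Imperfect fields are handled by adjoining all
$p$-power roots of $x$ and then taking fixed fields in a separable
closure. This avoids the difficulties listed at the end of
\cite[Section~4]{BK1}.
\end{remark}

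\section{Failure of amalgamation for bounded PAC fields}\label{sec:papa}

To prove Theorem~\ref{thm:papa}, we exhibit a difference equation which
has at most one solution in any model. We then use
Proposition~\ref{prop:modify} to solve it in two incompatible ways.

Let $F$, $\ell$ and $T$ be as in the theorem, and let $f$ and $\varphi$
be as in Section~\ref{sec:pac}. If $F\preccurlyeq M$, then $M/F$ is
regular, and the two fields have the same finite number of extensions of
each degree. Hence $\Gal(M)\to\Gal(F)$ is an isomorphism.

Choose a finite Galois extension of $F$ which contains the $\ell$-th
roots of unity and has degree divisible by $\ell$. Let $F'$ be the fixed
field of an automorphism of order $\ell$. Then $F'$ contains the
$\ell$-th roots of unity, since their group has no automorphism of order
$\ell$. By Kummer theory, some $c\in F'$ is not an $\ell$-th power in
$F'$. Fix a basis $\theta_1,\ldots,\theta_d$ of $F'/F$, and let
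$C\in\mathrm{GL}_d(F)$ be the matrix of multiplication by $c$.

\begin{lemma}\label{lem:unique}
Let $(M,\sigma)$ be a model over $F$ and $e\in M^d$. The equation
$\sigma(x)=Cx+e$ has at most one solution in $M^d$.
\end{lemma}

\begin{proof}
Extend $\sigma$ to $M':=M\otimes_FF'$ by the identity on $F'$. The map
$\Gal(M')\to\Gal(F')$ is an isomorphism, so by Kummer theory $F'$ and $M'$
have the same classes modulo $\ell$-th powers. Thus $c$ is not an
$\ell$-th power in $M'$, whereas $\sigma(u)/u$ is one for every nonzero
$u\in M'$. If $x\ne x'$ were solutions, then
$u:=\sum_j\theta_j(x_j-x'_j)$ would be nonzero with $\sigma(u)=cu$.
\end{proof}

Next we need a base model over which the solution is generic.

\begin{lemma}\label{lem:free}
Let $(M,\sigma)$ be a model over $F$ and let $V$ be an absolutely
irreducible affine variety of dimension $r$ over $M$. Some extension of
$(M,\sigma)$ contains a point $v$ of $V$ such that
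$M(\sigma^i(v):i\in I)$ has transcendence degree $r|I|$ over $M$ for every
finite $I\subseteq\Z$.
\end{lemma}

\begin{proof}
Order $\Gamma:=\bigoplus_{\Z\times\{1,\ldots,r\}}\Q$ lexicographically,
and let $t_{i,j}\in M((\Gamma))$ be the monomials corresponding to the
standard basis. Extend $\sigma$ to $M((\Gamma))$ by letting it act on the
coefficients and shift the exponents, so that
$\sigma(t_{i,j})=t_{i+1,j}$.

The variety $V$ has a smooth $M$-point. Expansion in local parameters at
this point embeds $M(V)$ in the fraction field of
$M[[t_{0,1},\ldots,t_{0,r}]]\subseteq M((\Gamma))$, with the parameters
going to the $t_{0,j}$. Let $v$ be the image of the generic point. Then
$M(\sigma^i(v))$ is algebraic over its subfield
$M(t_{i,1},\ldots,t_{i,r})$, and the $t_{i,j}$ are algebraically
independent over $M$. Conclude by Lemmas~\ref{lem:hahn}
and~\ref{lem:completion}.
\end{proof}

\begin{lemma}\label{lem:base}
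There are models $(K,\sigma)\subseteq(M,\sigma)$ over $F$ and $x\in M^d$
such that:
\begin{enumerate}
\item $x$ is algebraically independent over $K$;
\item $e:=\sigma(x)-Cx$ lies in $K^d$, and the entries of the tuples
$\sigma^i(e)$, $i\in\Z$, are algebraically independent over $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:free}, applied to $(F,\id)$ and $\mathbb A^d$, gives a
model $(M_0,\sigma)$ and $x\in M_0^d$ such that the entries of all
$\sigma^i(x)$ are algebraically independent over $F$. Put
$e:=\sigma(x)-Cx$ and $A_0:=F(\sigma^i(e):i\in\Z)$. The $2n+1$ tuples
$x,\sigma^{-n}(e),\ldots,\sigma^{n-1}(e)$ generate the same field over $F$
as $\sigma^{-n}(x),\ldots,\sigma^n(x)$. So their entries are algebraically
independent over $F$.

Consider pairs $(A,M)$ in which $(M,\sigma)$ extends $(M_0,\sigma)$ and
$A\supseteq A_0$ is a subfield of $M$ such that $\sigma(A)=A$ and $x$ is
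algebraically independent over $A$. Such pairs are closed under unions of
chains, and under replacing $A$ by its relative algebraic closure in $M$.

Given an absolutely irreducible affine variety $V$ over $A$, we may also
pass to the extension from Lemma~\ref{lem:free} and replace $A$ by
$A(\sigma^i(v):i\in\Z)$. Indeed, comparing transcendence degrees shows
that this field is free from $M$ over $A$, so $x$ remains algebraically
independent over it.

Iterating these steps, we reach a pair $(K,M)$ in which $K$ is PAC and
relatively algebraically closed in $M$. In particular, $K$ is perfect.
The maps $\Gal(M)\to\Gal(K)\to\Gal(F)$ are surjective and their composite
is bijective, so both are bijective. Hence
$F\preccurlyeq K\preccurlyeq M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:papa}]
Take $K$, $M$, $x$ and $e$ from Lemma~\ref{lem:base}, and let $L$ be the
relative algebraic closure of $K(x)$ in $M$. Then $\sigma(L)=L$. Extend
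$\sigma|_L$ to $\Omega=L^{\alg}$; the extension is affine. As in the last
proof, the maps $\Gal(M)\to\Gal(L)\to\Gal(K)$ are bijective. The inverse
of the second one is a section $s'$. It is equivariant, because $\sigma$
normalizes $\Gal(L)$.

The hyperplanes in $\Sigma_0$ are defined over $F^{\alg}$. For $n\ge1$, we
have
\[
\sigma^n(x)=C^nx+\sum_{j=0}^{n-1}C^{\,n-1-j}\sigma^j(e).
\]
So for $\beta\in B$, the linear part of $\sigma^n(x_1-\beta)$ is nonzero
with coefficients in $F$, while its constant term is transcendental over
$F$ by Lemma~\ref{lem:base}(ii). Hence no member of $\sigma^n\Sigma_0$ is
defined over $F^{\alg}$, and the sets $\sigma^i\Sigma_0$ are pairwise
disjoint.

Apply Proposition~\ref{prop:modify} to $s'$ and $\Sigma_0$ twice, taking
for $s''$ the sections $s_0$ and $s_\infty$ of Lemma~\ref{lem:covers}. By
Lemma~\ref{lem:realize}, we obtain extensions $(K^+,\sigma)$ and
$(K^-,\sigma)$ of $(K,\sigma)$ containing solutions $x^+$ and $x^-$ of
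$\sigma(x)=Cx+e$ such that
\[
K^+\models\varphi(x_1^+,0),\qquad K^-\models\neg\varphi(x_1^-,0).
\]
Embeddings into an amalgam over $(K,\sigma)$ would be elementary on the
fields. The images of $x^+$ and $x^-$ would therefore be distinct
solutions, contrary to Lemma~\ref{lem:unique}.
\end{proof}

\section{A generic automorphism of a symplectic space}\label{sec:sp}

In this section we prove Theorem~\ref{thm:sp}. The point is that solving
a difference equation over a symplectic space amounts, after finitely
many choices, to extending a linear functional. Whether this can be done
is a first-order condition.

Fix a finite field $k$. An \emph{alternating space} is a $k$-vector space
with an alternating bilinear form $\beta$, possibly degenerate. We use the
language of $k$-vector spaces with a binary predicate for $\beta(x,y)=c$
for each $c\in k$.

We recall the basic properties of $\Sp_k$. In a model, every functional on
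a finite subspace has the form $\beta(v,\cdot)$ for infinitely many $v$.
By back-and-forth, $\Sp_k$ is complete, $\aleph_0$-categorical and
eliminates quantifiers. The same observation shows that the formula
$\beta(x,y)=0$ has the independence property, so $\Sp_k$ is unstable. For
supersimplicity, which we do not use, see \cite{ChHr}. Finally, every
infinite alternating space $W$ embeds in a model of $\Sp_k$, namely
$W\oplus W^*$ with the form
$((v,g),(v',g'))\mapsto\beta(v,v')+g'(v)-g(v')$.

Let $\theta(x,x',y)$ be a quantifier-free formula not involving $\sigma$,
where $x$ and $x'$ are $n$-tuples. For $\kappa\in k^n$ and an $n$-tuple
$b$ of vectors, write $\kappa\cdot b:=\sum_i\kappa_ib_i$.

\begin{lemma}\label{lem:sp1}
Let $(V,\sigma)\models(\Sp_k)_\sigma$ and let $a$ be a tuple from $V$. The
formula $\exists x\,\theta(x,\sigma(x),a)$ holds in an extension of
$(V,\sigma)$ if and only if there are an alternating space $W\supseteq V$
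with $\dim(W/V)\le2n$ and tuples $b,b'\in W^n$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $W\models\theta(b,b',a)$;
\item for each $\kappa\in k^n$, we have $\kappa\cdot b\in V$ if and only
if $\kappa\cdot b'\in V$, and in that case
$\sigma(\kappa\cdot b)=\kappa\cdot b'$;
\item $\beta(b_i,b_j)=\beta(b'_i,b'_j)$ for all $i,j$;
\item $\beta(b_i,w)=\beta(b'_i,\sigma(w))$ for all $i$ and all $w\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a solution $b$ in an extension, put $b':=\sigma(b)$ and
$W:=V+\langle b,b'\rangle$. Conversely, by (b), the map $\sigma$ extends
to a linear bijection $V+\langle b\rangle\to V+\langle b'\rangle$ sending
$b$ to $b'$. By (c) and (d), it preserves $\beta$. Embed $W$ in a
sufficiently homogeneous model of $\Sp_k$. By quantifier elimination, our
map extends to an automorphism of that model, and by (a), the tuple $b$
is a solution.
\end{proof}

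\begin{proposition}\label{prop:sp}
There is a formula $\theta^\sharp(y)$ in the language with $\sigma$ such
that, for all $(V,\sigma)\models(\Sp_k)_\sigma$ and all $a$ from $V$, we
have $(V,\sigma)\models\theta^\sharp(a)$ if and only if
$\exists x\,\theta(x,\sigma(x),a)$ holds in an extension of $(V,\sigma)$.
\end{proposition}

\begin{proof}
We write the data of Lemma~\ref{lem:sp1} in coordinates:
\[
W=V\oplus k^m,\qquad b_i=v_i+\xi_i,\qquad b_i'=v_i'+\xi_i',
\]
where $m\le2n$, $v_i,v_i'\in V$ and $\xi_i,\xi_i'\in k^m$. The alternating
forms on $W$ extending the form of $V$ are exactly those given by
\[
\beta(w+\xi,\,w'+\eta)
=\beta(w,w')+\lambda(\xi\otimes w')-\lambda(\eta\otimes w)+\omega(\xi,\eta),
\]
where $\omega$ is an alternating form on $k^m$ and $\lambda$ is an
arbitrary linear functional on $k^m\otimes V=V^m$.

Let $z_1,\ldots,z_q\in V^m$ list the vectors $\varepsilon\otimes u$, where
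$\varepsilon$ is a standard basis vector of $k^m$ and $u$ is an entry of
the tuple $(v,v',a)$. A \emph{pattern} consists of $m$, the vectors
$\xi_i$ and $\xi_i'$, the form $\omega$, and scalars
$c_1,\ldots,c_q\in k$, which are to be the values $\lambda(z_j)$. Since
$k$ is finite, there are finitely many patterns. Fix one of them.

Suppose that $\lambda(z_j)=c_j$ for all $j$. A linear equation in $b,b',a$
splits into an equation in $k^m$, which is decided by the pattern, and an
equation in $v,v',a$. The value of $\beta$ on two linear combinations of
$b,b',a$ is the sum of a scalar determined by the pattern and the value of
$\beta$ on two linear combinations of $v,v',a$. Hence (a)--(c) are
together equivalent to a quantifier-free condition $\chi(v,v',a)$ in
$(V,\sigma)$. The formula $\chi$ depends only on $\theta$ and the pattern.

Condition (d) is equivalent to $\lambda\circ D=h$, where the linear maps
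$D\colon V^n\to V^m$ and $h\colon V^n\to k$ are defined by
\begin{align*}
D(w_1,\ldots,w_n)&:=\sum_i\bigl(\xi_i\otimes w_i-\xi_i'\otimes\sigma(w_i)\bigr),\\
h(w_1,\ldots,w_n)&:=\sum_i\bigl(\beta(v_i',\sigma(w_i))-\beta(v_i,w_i)\bigr).
\end{align*}
The requirements $\lambda\circ D=h$ and $\lambda(z_j)=c_j$ prescribe
$\lambda$ on the subspace $D(V^n)+\langle z_1,\ldots,z_q\rangle$. A
functional on a subspace always extends to $V^m$. So a suitable $\lambda$
exists if and only if the prescription is consistent, that is,
\[
\bigwedge_{\kappa\in k^q}\ \forall w\in V^n\ \Bigl(
D(w)+\sum_j\kappa_jz_j=0\ \longrightarrow\ h(w)+\sum_j\kappa_jc_j=0\Bigr).
\]
This is a first-order condition $\rho(v,v',a)$ in $(V,\sigma)$, again
depending only on the pattern. By Lemma~\ref{lem:sp1}, we may take for
$\theta^\sharp(y)$ the disjunction, over all patterns, of the formulas
$\exists v\,\exists v'\,[\chi(v,v',y)\wedge\rho(v,v',y)]$.
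\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp}]
After introducing a new variable for each argument of $\sigma$, every
existential formula takes the form $\exists x\,\theta(x,\sigma(x),y)$ with
$\theta$ as above. By Proposition~\ref{prop:sp}, a model of
$(\Sp_k)_\sigma$ is existentially closed if and only if it satisfies all
the sentences
\[
\forall y\,\bigl(\theta^\sharp(y)\longrightarrow
\exists x\,\theta(x,\sigma(x),y)\bigr).
\]
The existentially closed models thus form an elementary class, and their
theory is the model companion.
\end{proof}

By Kikyo's theorem, $(\Sp_k)_\sigma$ must fail the amalgamation property.
We check this directly, and see along the way why the argument of
Section~\ref{sec:pac} does not apply.

\begin{example}
Let $(V,\sigma)\models(\Sp_k)_\sigma$ and $a,b\in V$. Some extension
contains a fixed vector $x$ with $\beta(x,a)\ne\beta(x,b)$ if and only if
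$a-b\notin(\sigma-1)V$. Indeed, a fixed vector is orthogonal to
$(\sigma-1)V$, and by Lemma~\ref{lem:sp1} every functional vanishing on
$(\sigma-1)V$ is represented by a fixed vector in an extension. The
obstruction $a-b\in(\sigma-1)V$ holds for $b=\sigma^n(a)$. Unlike
membership in the orbit of $a$, it is first-order, so it persists at the
ultralimit.

Now let $V$ have a symplectic basis $(e_i,f_i)_{i\in\Z}$, with
$\beta(e_i,f_i)=1$, and let $\sigma$ shift the indices by one. Since
$e_0\notin(\sigma-1)V$, one extension contains a fixed $x$ with
$\beta(x,e_0)\ne0$. Another extension contains $y$ with
$\sigma(y)=y+e_0$. To see this, apply Lemma~\ref{lem:sp1} to
$W=V\oplus ky$, where $\beta(y,f_i)=1$ for $i<0$ and $y$ is orthogonal to
the other basis vectors. In an amalgam we would have
$\beta(x,e_0)=\beta(x,\sigma(y))-\beta(x,y)=0$, which is impossible.
\end{example}

\begin{remark}
We close with three questions which the arguments above leave open.
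\begin{enumerate}
\item Must a complete theory admitting a generic automorphism be simple?
By Theorem~\ref{thm:sp} it need not be stable, and by \cite{KS} it cannot
have the strict order property.
\item Must an infinite field whose theory admits a generic automorphism
be separably closed? Theorem~\ref{thm:pac} treats only PAC fields.
\item Does Theorem~\ref{thm:papa} extend to all bounded PAC fields which
are not separably closed? The remaining cases are imperfect fields and
fields of characteristic $p$ with pro-$p$ absolute Galois group.
Boundedness cannot be dropped, by \cite[Theorem~1.1]{BK2}.
\end{enumerate}
\end{remark}

\end{document}
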